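\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{A Donaldson-Uhlenbeck-Yau Theorem for a Finsler Monge-Amp\`ere Equation on Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vector bundle Monge-Amp\`ere equation can lose ellipticity along continuity paths. We replace it by an equation for a Finsler metric, which is the Calabi-Yau equation in rank one and the Hermitian-Einstein equation on curves, and which preserves ellipticity. For this equation we prove a non-perturbative existence-stability correspondence in every rank and dimension. A simple ample bundle has a smooth solution, for any prescribed volume form, if and only if a numerical invariant $\delta$ exceeds one, and the solution is unique up to scale. In rank two this is a condition on line subsheaves. At large volume it lies between slope stability and slope semistability. As an application we obtain a Bogomolov type inequality for the top Segre class.
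\end{abstract}

\section{Introduction}

By Yau's theorem \cite{Yau}, an ample line bundle has a metric whose curvature has any prescribed volume form of the right mass. By the Donaldson-Uhlenbeck-Yau theorem \cite{Don,UY}, a slope stable vector bundle has a Hermitian-Einstein metric. Pingali \cite{Pin} proposed to combine the two problems in the vector bundle Monge-Amp\`ere (vbMA) equation
\begin{equation}\label{vbma}
\Big(\frac{\sqrt{-1}}{2\pi}F_h+\theta\,\Id\Big)^n=\eta\,\Id .
\end{equation}
Here $h$ is a Hermitian metric on a holomorphic bundle $E$ of rank $r$ over a compact connected K\"ahler manifold $X$ of dimension $n$, and $\eta$ is a volume form. We have included a closed real $(1,1)$-form $\theta$, because on surfaces the $J$-equation and the deformed Hermitian-Yang-Mills (dHYM) equation take this shape after completing the square. The hope was for an equivalence between solvability and a stability condition involving higher Chern classes, and for inequalities between these classes.

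For equations of this kind, correspondences are known near the large-volume limit \cite{DMS}, near a given solution \cite{Del}, and for certain equivariant bundles on products of curves \cite{Pin,CZ,LS}. Necessary conditions in rank two on surfaces are studied in \cite{Pin,KS}. Chen and Ghosh \cite{CG} found a basic obstacle to a general theory. The continuity method needs a positivity condition $K$ which implies ellipticity and passes to limits of solutions, and they showed that no pointwise condition does this for \eqref{vbma} when $n,r\ge3$. Section \ref{sec:example} gives a family of global solutions in which ellipticity is lost.

In this paper we show that condition $K$, the correspondence and the Chern class inequality can all be obtained if one allows Finsler metrics and changes the equation accordingly.

We first introduce the equation. Let $\pi:P\to X$ be the bundle of lines in $E^*$, and put
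\[
m=r-1,\qquad N=n+m,\qquad \xi=c_1(\cO_P(1))+\pi^*[\theta],\qquad s_j=\pi_*\xi^{m+j}.
\]
The $s_j$ are the twisted Segre classes, and $s_1=c_1(E)+r[\theta]$. We call $(E,\theta)$ \emph{ample} if $\xi$ is a K\"ahler class. For $\theta=0$ this is the ampleness of $E$. Every $E$ becomes ample when $\theta$ is a large K\"ahler form.

A \emph{Finsler metric} is a smooth positive function $G$ on the complement of the zero section of $E^*$ with $G(zw)=|z|^2G(w)$ for $z\in\mathbb C^*$. It defines a form
\[
\chi_G=dd^c\log G+\pi^*\theta\in\xi,\qquad dd^c=\tfrac{\sqrt{-1}}{2\pi}\partial\bar\partial .
\]
It also defines a probability measure $\mu_G$ on each fibre $P_x$, namely the image of the normalised Lebesgue measure on the unit ball $\{G<1\}\subset E_x^*$. Let $\eta$ be a volume form with $\binom Nn\int_X\eta=s_n$. The \emph{Finsler Monge-Amp\`ere (FMA) equation} is
\begin{equation}\label{fma}
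\chi_G^N=\binom Nn\,\pi^*\eta\wedge\mu_G,\qquad \chi_G>0 .
\end{equation}

For $r=1$ this is the Calabi-Yau equation. If $G$ is dual to a Hermitian metric $h$ and $\Theta=\frac{\sqrt{-1}}{2\pi}F_h+\theta\,\Id$, then \eqref{fma} asks that $\langle\Theta v,v\rangle^n=\eta$ for every unit vector $v$, whereas \eqref{vbma} asks that $\langle\Theta^nv,v\rangle=\eta$. The first system is overdetermined for Hermitian metrics when $n,r\ge2$, which is why we enlarge the class of metrics.

Our condition $K$ is $\chi_G>0$. It implies ellipticity, since $\mu_G$ involves no derivatives of $G$. It passes to $C^2$ limits of solutions, since the right side of \eqref{fma} is positive. The same is true along the continuity path
\begin{equation}\label{path}
\chi_G^N=\binom Nn\,\pi^*\eta\wedge\mu_{G_0^{1-\lambda}G^\lambda},\qquad \chi_G>0,\qquad 0\le\lambda\le1,
\end{equation}
where $G_0$ is fixed and $\chi_{G_0}>0$. Yau's theorem solves \eqref{path} at $\lambda=0$.

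Next we introduce the stability condition. Let $Y$ be a prime divisor on a smooth K\"ahler modification $p:P'\to P$. Call $Y$ \emph{horizontal} if $\pi(p(Y))=X$. Put
\[
A(Y)=1+\mathrm{ord}_Y(K_{P'/P}),\qquad S(Y)=\frac1{\xi^N}\int_0^\infty\vol(p^*\xi-\tau[Y])\,d\tau .
\]

\begin{defn}
We set $\delta(E,\theta)=\inf_Y A(Y)/(rS(Y))$, where $Y$ runs over the horizontal divisors and $\inf\emptyset=+\infty$. We call $(E,\theta)$ \emph{stable} if $\delta(E,\theta)>1$.
\end{defn}

We can now state the results.

\begin{thm}\label{main}
Let $(E,\theta)$ be ample. The following are equivalent.
\begin{enumerate}
\item $(E,\theta)$ is stable.
\item $E$ is simple and \eqref{fma} has a smooth solution for some $\eta$.
\item $E$ is simple and \eqref{fma} has a smooth solution for every $\eta$.
\end{enumerate}
In this case the solution for each $\eta$ is unique up to a constant factor. Moreover, for any ample $(E,\theta)$ and $0<\lambda<1$, equation \eqref{path} is solvable if and only if $\lambda<\delta(E,\theta)$.
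\end{thm}

In rank two only subsheaves have to be tested, and no uniformity is needed.

\begin{thm}\label{ranktwo}
An ample pair $(E,\theta)$ of rank two is stable if and only if
\begin{equation}\label{sub}
\int_0^1\vol\big((1-\tau)\xi+\tau\pi^*(c_1(L)+[\theta])\big)\,d\tau<\frac12\,\xi^{n+1}
\end{equation}
for every line bundle $L$ with a non-zero map $L\to E$.
\end{thm}

\begin{remark}
If $\ell=c_1(L)+[\theta]$ is nef, then \eqref{sub} reads $\frac2{n+2}\sum_{j=0}^ns_{n-j}\ell^j<s_n$. On a curve this is the slope inequality. On a surface, for an extension $0\to L\to E\to I_Z\otimes L'\to0$, it is
\[
(c_1(L)+[\theta])^2+\mathrm{length}(Z)<(c_1(L')+[\theta])^2 .
\]
\end{remark}

\begin{thm}\label{large}
Let $\omega$ be a K\"ahler form and let $E$ have any rank.
\begin{enumerate}
\item If $E$ is slope stable with respect to $\omega$, then $(E,k\omega)$ is stable for all large $k$. For $\eta$ proportional to $\omega^n$, the suitably normalised solutions converge uniformly to the Hermitian-Einstein metric as $k\to\infty$.
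\item If $E$ is not slope semistable, then $\delta(E,k\omega)<1$ for all large $k$.
\end{enumerate}
\end{thm}

\begin{thm}\label{segre}
Every ample pair $(E,\theta)$ satisfies
\[
\min\{\delta(E,\theta),1\}^n\,s_n\le\binom{n+r-1}{n}\Big(\frac{s_1}r\Big)^n .
\]
If $s_n=\binom{n+r-1}n(s_1/r)^n$, then every solution of \eqref{fma} comes from a projectively flat Hermitian metric.
\end{thm}

\begin{remark}
When $n=1$ the last equality always holds, so \eqref{fma} is exactly the Hermitian-Einstein equation. For $n=2$ and $\delta\ge1$ we recover Bogomolov's inequality. For $n=3$, $\theta=0$ and $\delta\ge1$ we get
\[
c_1^3-2c_1c_2+c_3\le\frac{(r+1)(r+2)}{6r^2}\,c_1^3 .
\]
\end{remark}

These theorems concern \eqref{fma}. They do not assert that the matrix equation \eqref{vbma} is solvable, and we do not treat the $J$-equation or the dHYM equation in dimension $n\ge3$.

To our knowledge, equation \eqref{fma} and the invariant $\delta(E,\theta)$ are new, but they have close relatives. The measures $\mu_G$ appear in the relative K\"ahler-Ricci flow of Berman \cite{Berm}, which Naumann \cite{Nau} applied to ample bundles. Finsler and fibred forms of the Hermitian-Einstein equation, which are degenerate elliptic, are studied in \cite{Kob,FLW,Fin}. Our $\delta$ is modelled on the invariant of Fujita-Odaka and Blum-Jonsson \cite{FO,BJ}. The proof of Theorem \ref{main} follows the variational approach to K\"ahler-Einstein metrics \cite{BBGZ,BBEGZ,DR,BBJ}, especially the version of Darvas and Zhang \cite{DZ}. The new object is a Ding functional in which the logarithm is taken fibre by fibre and then averaged over $X$. Berndtsson's positivity theorem \cite{B09} makes this functional convex, shows that it detects exactly the horizontal divisors, and gives the second order estimate.

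Section \ref{sec:prelim} collects the tools. Theorem \ref{main} is proved in Sections \ref{sec:reg}--\ref{sec:nec}. Theorems \ref{ranktwo}, \ref{large} and \ref{segre} are proved in Sections \ref{sec:two}, \ref{sec:large} and \ref{sec:segre}. Section \ref{sec:example} compares the two equations on $\mathbb P^3$.

\section{Preliminaries}\label{sec:prelim}

Fix $G_0$ with $\chi_0=\chi_{G_0}>0$. For $G=G_0e^u$ we write $\chi_u=\chi_0+dd^cu$ and $\mu_u=\mu_G$. Norms and Laplacians of a K\"ahler form $dd^c\varphi$ are computed from the matrix $(\varphi_{i\bar j})$.

\subsection{The fibre measures}

Take a local holomorphic frame of $E^*$ and affine fibre coordinates $y$. Let $\varphi(x,y)$ be $\log G(x,(1,y))$ plus a local potential of $\theta$. Integration along complex lines shows that $\mu_G$ is the normalisation of $e^{-r\varphi}dy$, where $dy$ is Lebesgue measure. Hence
\[
\mu_u=e^{-ru+r\psi(u)}\mu_0,\qquad \psi(u)(x)=-\frac1r\log\int_{P_x}e^{-ru}\mu_0 .
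\]
We use these formulas for singular $u$ as well. The local forms
\[
\Omega_u=-\frac1r\,dd^c\log\int e^{-r\varphi}dy
\]
define a global form in the class $s_1/r$, and $\Omega_u=\Omega_0+dd^c\psi(u)$.

A K\"ahler form $\chi$ on $P$ splits orthogonally as $\chi^V+\chi^H$, where $\chi^V$ is its restriction to the fibres. At a point of $P_x$, we regard $\chi^H$ as a form on $T_xX$. Its value on a vector is the minimum of $\chi$ over all lifts of that vector. We have $\chi^N=\binom Nn(\chi^H)^n\wedge(\chi^V)^m$.

A path $u_t$ is a \emph{subgeodesic} if $u_{\mathrm{Re}\,z}$ is $\chi_0$-plurisubharmonic ($\chi_0$-psh) on the product of $P$ with a strip.

\begin{lem}[\cite{B09,BP,B15}]\label{bern}
In (1) and (2), let $u$ be smooth with $\chi_u>0$, and let $\langle\cdot\rangle$ be the fibre average for $\mu_u$.
\begin{enumerate}
\item Every smooth complex function $f$ on $P_x$ satisfies $\langle|\bar\partial f|^2_{\chi_u^V}\rangle\ge r\langle|f-\langle f\rangle|^2\rangle$.
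\item $\Omega_u\ge\langle\chi_u^H\rangle$.
\item If $u$ is $\chi_0$-psh, then $\psi(u)$ is $\Omega_0$-psh or identically $-\infty$. If $u_t$ is a bounded subgeodesic, then $\psi(u_t)(x)$ is convex in $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is H\"ormander's estimate for the weight $r\varphi$ on $-K_{P_x}$. For a coordinate $x$ on the base, the coefficient of $\Omega_u$ is $\langle\varphi_{x\bar x}\rangle-r\langle|\varphi_x-\langle\varphi_x\rangle|^2\rangle$. The coefficient of $\chi_u^H$ is $\varphi_{x\bar x}-|\bar\partial_y\varphi_x|^2$. So (2) follows from (1). Part (3) is the version for singular weights proved in the cited papers.
\end{proof}

\subsection{The functional}

Put $dV=\eta/\int_X\eta$ and $\MA(u)=\chi_u^N/\xi^N$. Equation \eqref{path} becomes
\begin{equation}\label{eq}
\MA(u)=\pi^*dV\wedge\mu_{\lambda u}.
\end{equation}
From now on $0<\lambda\le1$.

Let $\cI$ be the Monge-Amp\`ere energy, normalised by $d\cI=\MA$ and $\cI(0)=0$. It is increasing, continuous along decreasing sequences, and satisfies $\cI(v)-\cI(u)\le\int(v-u)\MA(u)$. Let $\cE^1$ be the space of $\chi_0$-psh functions with $\cI>-\infty$, and let
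\[
\cE^1_C=\{u\in\cE^1:\ \sup u=0,\ \cI(u)\ge-C\}.
\]
We use the following standard facts \cite{BBGZ,BBEGZ,B15}.
\begin{itemize}
\item[(P1)] $\cE^1_C$ is compact in $L^1$, and $\cI$ is upper semicontinuous. The map $u\mapsto e^{-u}$ is continuous from $\cE^1_C$ to $L^q$ for each finite $q$. Functions in $\cE^1$ have zero Lelong numbers on every modification.
\item[(P2)] Two bounded $\chi_0$-psh functions are joined by a weak geodesic, which is the largest subgeodesic with these boundary values. It is uniformly Lipschitz in $t$, and $\cI$ is affine along it.
\item[(P3)] For $u\in\cE^1$ and continuous $f$, the function $t\mapsto\cI(\mathrm{Env}(u+tf))$ has derivative $\int f\,\MA(u)$ at $0$. Here $\mathrm{Env}$ denotes the largest $\chi_0$-psh minorant.
\end{itemize}
Define
\[
\cL_\lambda(u)=\frac1\lambda\int_X\psi(\lambda u)\,dV,\qquad \cD_\lambda=\cL_\lambda-\cI .
\]
The functional $\cL_\lambda$ is increasing. The functional $\cD_\lambda$ is unchanged by adding constants, and $\cD_\lambda(0)=0$.

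\begin{lem}\label{functional}
$\cL_\lambda$ is finite and continuous on each $\cE^1_C$, and $\cD_\lambda$ is convex along bounded geodesics. The infimum of $\cD_\lambda$ over $\cE^1$ equals its infimum over bounded potentials.
\end{lem}

\begin{proof}
By (P1), the function $x\mapsto\int_{P_x}e^{-r\lambda u}\mu_0$ depends continuously on $u\in\cE^1_C$ as an element of $L^1(X)$. It is at least $1$, and $\log$ is Lipschitz on $[1,\infty)$. This gives the first claim. Convexity follows from Lemma \ref{bern}(3) and (P2). For the last claim, apply monotone convergence to $\max(u,-j)$.
\end{proof}

\subsection{Divisors and geodesic rays}

Let $Y\subset P'$ be a prime divisor. Let $\nu(v,Y)$ be the generic Lelong number of $v\circ p$ along $Y$, normalised so that $\log|y_1|^2$ has Lelong number $1$ along $\{y_1=0\}$. Let $T=T(Y)$ be the largest $\tau$ for which $p^*\xi-\tau[Y]$ is pseudoeffective. For a K\"ahler form $\chi\in\xi$ define
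\begin{equation}\label{ray}
v_\tau=\sup\{v\le0:\ v\text{ is $\chi$-psh},\ \nu(v,Y)\ge\tau\},\qquad
w_t=\Big(\sup_{0\le\tau\le T}(v_\tau+t\tau)\Big)^*,
\end{equation}
where $*$ is the upper semicontinuous regularisation. The function $v_\tau$ is itself a competitor in its definition, and $\sup v_\tau=0$. For $\tau<T$ its non-pluripolar mass is $\vol(p^*\xi-\tau[Y])$. The Ross-Witt Nystr\"om correspondence (\cite{RWN}, \cite[Section 3]{DZ}), applied to the maximal test curve $v_\tau$, gives the following.
\begin{itemize}
\item[(P4)] $w_t$ is a geodesic ray for $\chi$, with $w_t\ge0$, $\sup w_t=tT(Y)$, and energy $tS(Y)$ relative to $\chi$.
\end{itemize}

The next inequalities are well known for ample line bundles.

\begin{lem}\label{ST}
$\frac1{N+1}T(Y)\le S(Y)\le\frac N{N+1}T(Y)$.
\end{lem}

\begin{proof}
Put $V(\tau)=\vol(p^*\xi-\tau[Y])/\xi^N$ for $0<\tau<T$. The class $p^*\xi-\tau[Y]$ is the sum of $(1-\tau/T)p^*\xi$ and a pseudoeffective class. So $V(\tau)\ge(1-\tau/T)^N$.

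By \cite[Lemma 4.3]{DDL}, if $1<b<(1-V(\tau))^{-1/N}$, then some $\chi$-psh function lies below $bv_\tau$. This forces $b\tau\le T$. So $V(\tau)\le1-(\tau/T)^N$. Now integrate both bounds.
\end{proof}

We also need a horizontal form of the valuative criterion for integrability.

\begin{lem}\label{valuative}
Let $v$ be $\chi_0$-psh and $\kappa>0$. Suppose that there is no non-empty open $U\subset X$ for which $e^{-\kappa v}$ is integrable on $\pi^{-1}(U)$. Then for every $\varepsilon>0$ there is a horizontal $Y$ with $\kappa\,\nu(v,Y)\ge(1-\varepsilon)A(Y)$.
\end{lem}

\begin{proof}
Take $q>\kappa$ with $\kappa/q<\varepsilon$. Let $f=(f_1,\dots,f_l)$ be local generators of the multiplier ideal of $qv$. Then $|f|^2e^{-qv}$ is locally integrable. The Ohsawa-Takegoshi theorem gives $qv\le\log|f|^2+C$ locally; see \cite{Dem}. Take a log resolution of this ideal, and let $a_i$ be its order along each divisor $Y_i$ of the resolution. Then $a_i\le q\,\nu(v,Y_i)$.

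By H\"older's inequality,
\[
\int e^{-\kappa v}\le\Big(\int|f|^2e^{-qv}\Big)^{\kappa/q}\Big(\int|f|^{-2\kappa/(q-\kappa)}\Big)^{1-\kappa/q}.
\]
So $e^{-\kappa v}$ is locally integrable outside the images of those $Y_i$ with $\kappa a_i\ge(q-\kappa)A(Y_i)$. By hypothesis, one of these is horizontal. It satisfies $\kappa\,\nu(v,Y_i)\ge(1-\kappa/q)A(Y_i)$.
\end{proof}

\section{Regularity and Uniqueness for the FMA Equation}\label{sec:reg}

A \emph{solution} of \eqref{eq} will always be smooth with $\chi_u>0$.

\begin{prop}\label{reg}
The minimisers of $\cD_\lambda$ on $\cE^1$ are exactly the solutions of \eqref{eq}. The minimisers in $\cE^1_C$ are bounded in every $C^l$ norm.
\end{prop}

\begin{proof}
Let $u_0$ be a solution and let $u_t$ be a bounded geodesic starting at $u_0$. Since $\|u_t-u_0\|_\infty=O(t)$, equation \eqref{eq} gives
\[
\cL_\lambda(u_t)-\cL_\lambda(u_0)=\int(u_t-u_0)\MA(u_0)+O(t^2)\ge\cI(u_t)-\cI(u_0)+O(t^2).
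\]
So the convex function $\cD_\lambda(u_t)$ is nondecreasing. By Lemma \ref{functional}, $u_0$ is a minimiser.

Conversely, let $u\in\cE^1_C$ be a minimiser. For continuous $f$,
\[
\cL_\lambda(u+tf)-\cI(\mathrm{Env}(u+tf))\ge\cD_\lambda(\mathrm{Env}(u+tf))\ge\cD_\lambda(u),
\]
with equality at $t=0$. Differentiating with (P3), we find
\[
\MA(u)=e^{\psi^+-\psi^-}\pi^*dV\wedge\mu_0,\qquad \psi^+=r\,\pi^*\psi(\lambda u),\quad\psi^-=r\lambda u .
\]
As $\psi^+\le0$, (P1) bounds the density in $L^2$. Ko\l odziej's estimate \cite{Kol} and uniqueness of solutions in $\cE^1$ \cite{BBGZ} then bound $\|u\|_\infty$. Hence $\psi^\pm$ are bounded.

By Lemma \ref{bern}(3), we have $dd^c\psi^\pm\ge-C'\chi_0$. For densities of this form, the Laplacian estimate of \cite[Theorem 10.1]{BBEGZ} gives $\chi_u\le C''e^{-\psi^-}\chi_0$. Its constant depends only on $C'$, $\sup\psi^+$, $\|e^{-\psi^-}\|_{L^2}$ and the background data.

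Thus $u$ is bounded in $C^{1,\alpha}$, and so is $\psi(\lambda u)$. A weak solution with bounded Laplacian and positive H\"older density satisfies a $C^{2,\alpha}$ estimate \cite{Wang}. Since $\psi(\lambda u)$ is as regular as $u$, Schauder theory gives all higher estimates. Finally $\chi_u>0$, because $\chi_u\ge0$ and its determinant is positive.
\end{proof}

\begin{lem}\label{kernel}
Suppose that $\lambda<1$ or that $E$ is simple. At a solution $u$, the kernel of the linearisation of \eqref{eq} consists of the constants.
\end{lem}

\begin{proof}
Let $\langle\cdot\rangle$ be the fibre average for $\mu_{\lambda u}$. The linearised equation for a real function $f$ is
\[
\Delta f+r\lambda(f-\langle f\rangle)=0,
\]
where $\Delta$ is the Laplacian of $\chi_u$. Multiply by $f$ and integrate against $\MA(u)=\pi^*dV\wedge\mu_{\lambda u}$. We obtain
\begin{equation}\label{energy}
\int|\bar\partial^Hf|^2+\int|\bar\partial^Vf|^2=r\lambda\int(f-\langle f\rangle)^2 .
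\end{equation}
Now $\chi_{\lambda u}=(1-\lambda)\chi_0+\lambda\chi_u\ge\lambda\chi_u$. By Lemma \ref{bern}(1) applied to $\lambda u$, the second term on the left of \eqref{energy} is at least the right side. Hence $\bar\partial^Hf=0$. If $\lambda<1$, the inequality is strict unless $\bar\partial^Vf=0$, so $f$ is constant.

Let $\lambda=1$. The vector field $W=\nabla^{1,0}f$ is vertical. The equation gives
\[
\mathrm{Ric}(\chi_u)=r\chi_u+\pi^*(\mathrm{Ric}(\eta)-r\Omega_u),
\]
so $\mathrm{Ric}(W,\overline W)=r|W|^2$. The Bochner formula and \eqref{energy} yield
\[
\int|\bar\partial W|^2=\int(\Delta f)^2-r\int|W|^2=0 .
\]
Holomorphic vertical vector fields on $P$ correspond to trace-free holomorphic endomorphisms of $E$. As $E$ is simple, $W=0$.
\end{proof}

\begin{prop}\label{unique}
If $\lambda<1$ or $E$ is simple, then two solutions of \eqref{eq} differ by a constant.
\end{prop}

\begin{proof}
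The linearisation is a compact perturbation of $\Delta:C^{2,\alpha}\to C^\alpha$. By Lemma \ref{kernel}, it is bounded below modulo constants. So solutions are isolated in $C^{2,\alpha}/\mathbb R$.

Join two solutions by a geodesic $u_t$. By convexity each $u_t$ is a minimiser. By Proposition \ref{reg}, the $u_t$ are solutions and are bounded in $C^3$. The path is continuous in $C^0$, hence in $C^{2,\alpha}$. So it is constant modulo $\mathbb R$.
\end{proof}

\section{Stability Implies Existence}\label{sec:exist}

\begin{prop}\label{exist}
If $\lambda<\delta(E,\theta)$, then there is a constant $C$ such that every bounded $\chi_0$-psh function $u$ with $\sup u=0$ and $\cD_\lambda(u)\le0$ lies in $\cE^1_C$. Consequently \eqref{eq} has a solution.
\end{prop}

\begin{proof}
The first claim gives a minimising sequence in $\cE^1_C$. By (P1) and Lemma \ref{functional} it subconverges to a minimiser, which is a solution by Proposition \ref{reg}. So it suffices to prove the first claim. Suppose that it fails along a sequence $u^j$, with $t_j=-\cI(u^j)\to\infty$.

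\medskip
\emph{Step 1: a limit ray.} Let $u^j_t$, $0\le t\le t_j$, be the geodesic from $0$ to $u^j$. Then $u^j\le u^j_t\le0$, so $\sup u^j_t=0$. Also $\cI(u^j_t)=-t$, and convexity of $\cD_\lambda$ gives $\cL_\lambda(u^j_t)\le-t$.

A subsequence converges in $L^1_{\rm loc}$ on $P\times\{\mathrm{Re}\,z>0\}$ to a subgeodesic $u_t\le0$. We may assume that $u^j_t\to u_t$ in $L^1(P)$ for almost every $t$. For these $t$,
\begin{equation}\label{limit}
\sup u_t=0,\qquad\cI(u_t)\ge-t,\qquad\cL_\lambda(u_t)\le-t .
\end{equation}

The path $u_t$ is convex in $t$ and bounded above, hence nonincreasing. For $\tau\le0$ put $\hat u_\tau=\inf_{t>0}(u_t-t\tau)$. By \eqref{limit}, $\hat u_0=\lim_{t\to\infty}u_t$ is not identically $-\infty$, and $\hat u_0\le\hat u_\tau\le0$. By Kiselman's minimum principle each $\hat u_\tau$ is $\chi_0$-psh. The family is concave and nonincreasing in $\tau$. Outside a pluripolar set, Legendre duality gives
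\begin{equation}\label{legendre}
u_t=\sup_{\tau\le0}(\hat u_\tau+t\tau).
\end{equation}

\medskip
\emph{Step 2: a horizontal divisor.} Choose $\beta>1$ and $0<\varepsilon<1$ with $\beta\lambda<(1-\varepsilon)\delta(E,\theta)$. Let $-1<\tau_0<0$.

Suppose that $e^{-r\lambda\hat u_{\tau_0}}$ were integrable on some $\pi^{-1}(U)$. By Lemma \ref{bern}(3), $\psi(\lambda\hat u_{\tau_0})$ would then be $\Omega_0$-psh, hence integrable on all of $X$. Since $u_t\ge\hat u_{\tau_0}+t\tau_0$, we would get $\cL_\lambda(u_t)\ge t\tau_0-C$. This contradicts \eqref{limit}.

So Lemma \ref{valuative} provides a horizontal $Y$ with
\[
a:=\nu(\hat u_{\tau_0},Y)\ge\frac{(1-\varepsilon)A(Y)}{r\lambda}\ge\beta S(Y)>0 .
\]

\medskip
\emph{Step 3: comparison with the ray of $Y$.} Write $S=S(Y)$ and $T=T(Y)$. Let $v_\tau$ and $w_t$ be given by \eqref{ray} for $\chi=\chi_0$. The function $g(\tau)=\nu(\hat u_\tau,Y)$ is convex and nondecreasing on $(-\infty,0]$, with values in $[0,T]$. Its right derivative $b$ at $\tau_0$ therefore satisfies
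\[
0\le b\le T/|\tau_0|,\qquad g(\tau)\ge a+b(\tau-\tau_0).
\]
If $b=0$, then \eqref{legendre} gives $u_t\le v_a$, contradicting the vanishing of Lelong numbers in (P1). So $b>0$.

For $\tau\le0$ put $\sigma=\max\{0,a+b(\tau-\tau_0)\}$. Then $\sigma\le g(\tau)$, so $\hat u_\tau\le v_\sigma$. Also $\tau\le\tau_0+(\sigma-a)/b$. By \eqref{legendre},
\[
u_t\le w_{t/b}+t(\tau_0-a/b).
\]
Take energies, and use \eqref{limit}, (P4) and Lemma \ref{ST}:
\[
-1\le\tau_0-\frac{a-S}b\le\tau_0-|\tau_0|(\beta-1)\frac ST\le\tau_0\Big(1+\frac{\beta-1}{N+1}\Big).
\]
This is false when $\tau_0$ is close to $-1$.
\end{proof}

\section{Existence Implies Stability}\label{sec:nec}

\begin{lem}\label{slope}
Let $u_0$ be smooth with $\chi_{u_0}>0$. Let $Y$ be horizontal, and let $w_t$ be its ray for $\chi=\chi_{u_0}$. Then
\[
\cD_\lambda(u_0+w_t)-\cD_\lambda(u_0)\le t\Big(\frac{A(Y)}{r\lambda}-S(Y)\Big)\qquad\text{for all }t\ge0 .
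\]
\end{lem}

\begin{proof}
Write $A=A(Y)$. At a general point of $Y$, the map $\pi\circ p:Y\to X$ is a submersion. Take a coordinate polydisc $U\times\{|y_i|\le1\}$ at such a point, in which $\pi\circ p$ is the projection to $U$ and $Y=\{y_1=0\}$. We may assume that it meets no other exceptional divisor. On each slice $\{x\}\times\{|y_i|\le1\}$, the measure $p^*\mu_0$ is then uniformly comparable to $|y_1|^{2A-2}dy$.

The maximum principle in $y_1$ gives $v_\tau\circ p\le\tau\log|y_1|^2+C$, uniformly in $\tau$. Hence $w_t\circ p\le C$ where $|y_1|^2<e^{-t}$. For $x\in U$ it follows that
\[
\int_{P_x}e^{-r\lambda(u_0+w_t)}\mu_0\ge C^{-1}e^{-At}.
\]
Thus $\psi(\lambda(u_0+w_t))\le At/r+C$ on $U$.

These functions are $\Omega_0$-psh. By $L^1$ compactness, the supremum of an $\Omega_0$-psh function over $X$ exceeds its supremum over $U$ by a bounded amount. So the same bound holds on $X$, with a larger $C$. With (P4), we obtain the asserted inequality up to an additive constant. The left side is convex in $t$ and vanishes at $0$, so the constant can be dropped.
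\end{proof}

\begin{prop}\label{necessary}
Suppose that \eqref{eq} has a solution $u_0$, and that $\lambda<1$ or $E$ is simple. Then $\lambda<\delta(E,\theta)$.
\end{prop}

\begin{proof}
Otherwise there are horizontal divisors $Y_j$ with $A(Y_j)\le(1+1/j)r\lambda S(Y_j)$. Write $S_j,T_j$ for their invariants and $w^j_t$ for their rays for $\chi_{u_0}$. Put
\[
t_j=\frac1{T_j-S_j},\qquad u^j=u_0+w^j_{t_j}-t_jT_j .
\]
By (P4), $\sup(u^j-u_0)=0$ and $\cI(u^j)=\cI(u_0)-1$. By Lemmas \ref{slope} and \ref{ST},
\[
\cD_\lambda(u^j)-\cD_\lambda(u_0)\le\frac{S_j}{j(T_j-S_j)}\le\frac Nj .
\]
So $u^j$ is a minimising sequence of bounded energy. A subsequence converges in $L^1$ to a minimiser $u^\infty$ with $\sup(u^\infty-u_0)=0$.

By Propositions \ref{reg} and \ref{unique}, $u^\infty=u_0$. Continuity of $\cL_\lambda$ then gives $\cD_\lambda(u^j)\to\cD_\lambda(u_0)+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
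In view of Propositions \ref{unique}, \ref{exist} and \ref{necessary}, it only remains to show that a stable $E$ is simple. Let $G$ solve \eqref{fma}, and let $B$ be a trace-free holomorphic endomorphism of $E^*$. The equation is invariant under bundle automorphisms, so $G\circ e^{zB}$ is a solution for every $z\in\mathbb C$.

By Propositions \ref{reg} and \ref{exist}, the oscillation of $\log(G\circ e^{zB}/G_0)$ is bounded independently of $z$. Since $\det e^{zB}=1$, the entire function $e^{zB}$ is bounded on each fibre. Hence $B=0$.
\end{proof}

\section{The Rank Two Case}\label{sec:two}

\begin{proof}[Proof of Theorem \ref{ranktwo}]
Here $N=n+1$. The image in $P$ of a horizontal divisor has dimension $n$, so it is a prime divisor of $P$. We may therefore take $P'=P$, and $A(Y)=1$. Thus stability means that $\sup_YS(Y)<1/2$.

Let $d\ge1$ be the degree of $Y$ on the fibres. Intersecting with the pullback of a volume form on $X$ gives $T(Y)\le1/d$. If $d\ge2$, Lemma \ref{ST} gives $S(Y)\le N/(2N+2)$. So these divisors can be ignored.

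If $d=1$, then $\cO(Y)=\cO_P(1)\otimes\pi^*L^{-1}$ for a line bundle $L$, and $Y$ is cut out by a non-zero map $L\to E$. Moreover
\[
\xi-\tau[Y]=(1-\tau)\xi+\tau\pi^*(c_1(L)+[\theta]),
\]
so the left side of \eqref{sub} equals $\xi^{n+1}S(Y)$. An arbitrary non-zero map $L\to E$ cuts out such a $Y$ plus an effective divisor, which can only decrease the volumes. Hence stability implies \eqref{sub}.

Conversely, \eqref{sub} gives $S(Y)<1/2$ for every $Y$ with $d=1$. If $S(Y)\ge1/4$, then $\xi-\frac14[Y]$ is pseudoeffective, so $[Y]\cdot\xi^n\le4\xi^{n+1}$. The pseudoeffective classes satisfying this bound form a compact set, which contains finitely many integral classes. Since $S(Y)$ depends only on $[Y]$, it takes finitely many values in $[1/4,1/2)$. So $\sup_YS(Y)<1/2$.
\end{proof}

\section{The Large-Volume Limit}\label{sec:large}

In this section we prove Theorem \ref{large}. The first part is an adiabatic perturbation argument of the kind used in \cite{Hong,Fine}.

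\begin{proof}[Proof of Theorem \ref{large}(1)]
A slope stable bundle is simple. By Theorem \ref{main}, it suffices to solve \eqref{fma} with $\eta$ proportional to $\omega^n$.

Let $G_0$ be dual to the Hermitian-Einstein metric $h$ of \cite{Don,UY}. Write $dd^c\log G_0=\gamma^V+\gamma^H$, using the splitting given by the Chern connection. Then $\gamma^V$ is the Fubini-Study form, $\mu_0=(\gamma^V)^m$, and $\tr_\omega\gamma^H$ is constant. Put $\varepsilon=1/k$ and $g_\varepsilon=\gamma^V+\varepsilon^{-1}\pi^*\omega$. Let $M(u)$ be the endomorphism which represents $\gamma^H+dd^cu$ with respect to $g_\varepsilon$. The equation is
\[
\Phi(u):=\log\det(1+M(u))+ru-r\psi(u)=\text{constant}.
\]
The metrics $g_\varepsilon$ have uniformly bounded geometry. We use their H\"older norms on $P$, with exponent $\alpha=1/2$.

\medskip
\emph{Step 1: the linear operators.} Let $\Delta_Vu$ and $\Delta_Hu$ be the traces of the vertical and horizontal blocks of $dd^cu$ with respect to $\gamma^V$ and $\omega$. Since $h$ is Hermitian-Einstein, the curvature term in $\Delta_H$ acts trivially on $P$. So $\Delta_H$ is the horizontal Laplacian of the unitary connection, and it commutes with $\Delta_V$.

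The eigenvalues of $-\Delta_V$ are $0,\ r,\ 2(r+1),\dots$. The first two eigenspaces make up the space $\mathcal H$ of functions $h(Bv,v)$, where $|v|=1$ and $B$ is a Hermitian endomorphism of $E$. Let $\Pi$ be the fibrewise orthogonal projection onto $\mathcal H$. On $\mathcal H$ we use the H\"older norms of $B$ with respect to $\omega$. Then $\Pi:C^\alpha(g_\varepsilon)\to C^\alpha(\omega)$ has norm $O(\varepsilon^{-1/4})$, and it is uniformly bounded as an operator on $C^\alpha(g_\varepsilon)$.

On $\mathcal H$ the operator $\Delta_H$ is the connection Laplacian. It is invertible modulo constants because $E$ is simple.

On $\ker\Pi$ the elliptic operator $\Box_\varepsilon=\Delta_V+r+\varepsilon\Delta_H$ is negative definite, hence invertible. If $\Box_\varepsilon\rho=f$ and $e(x)=\int_{P_x}\rho^2\mu_0$, then
\[
\varepsilon\Delta_\omega e\ge2(r+2)e-2\|f\|_\infty\sqrt e .
\]
The maximum principle gives $\sqrt e\le\|f\|_\infty$. Local Schauder estimates then give $\|\rho\|_{2,\alpha}\le C\|f\|_\alpha$, with $C$ independent of $\varepsilon$.

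\medskip
\emph{Step 2: the expansion.} Take $u=\varepsilon a+\varepsilon^2\rho$, with $a\in\mathcal H$ and $\Pi\rho=0$. Then
\[
M(u)=\varepsilon\big(M_H\oplus M_V(a)\big)+O(\varepsilon^{3/2}),
\]
where $M_H$ represents $\gamma^H$ with respect to $\omega$, and $M_V(a)$ is the vertical Hessian of $a$. Also $\tr M(u)=\Delta_Vu+\varepsilon\Delta_Hu$ up to a constant. Let $\langle\cdot\rangle$ be the fibre average for $\mu_0$. The operator $\Delta_V+r-r\langle\cdot\rangle$ is self-adjoint with kernel $\mathcal H$. Taylor's formula therefore gives, modulo constants,
\[
\varepsilon^{-2}\Phi(u)=\Delta_Ha+\Box_\varepsilon\rho-f_0+Q(a)+R_\varepsilon(a,\rho),
\]
where
\[
f_0=\tfrac12\tr M_H^2,\qquad Q(a)=-\tfrac12\tr M_V(a)^2+\tfrac{r^2}2\big\langle(a-\langle a\rangle)^2\big\rangle .
\]
On sets of $(a,\rho)$ bounded in $C^{2,\alpha}$, the remainder $R_\varepsilon$ and its Lipschitz constant are $O(\varepsilon^{1/2})$ in $C^\alpha(g_\varepsilon)$.

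We claim that $\Pi Q(a)=0$. Let $a=h(Bv,v)$. On each fibre, the potentials $\log h(e^{tB}v,v)=ta+t^2a_2+O(t^3)$ come from Hermitian metrics, so their fibre volume forms equal their measures $\mu$. The coefficient of $t^2$ in the logarithm of this identity is
\[
(\Delta_V+r-r\langle\cdot\rangle)a_2+Q(a)=0 .
\]
This proves the claim.

\medskip
\emph{Step 3: the fixed point.} Map $(a,\rho)$ to $(a',\rho')$, where
\[
a'=\Delta_H^{-1}\Pi\big(f_0-R_\varepsilon(a,\rho)\big),\qquad
\rho'=\Box_\varepsilon^{-1}\Big((1-\Pi)\big(f_0-R_\varepsilon(a,\rho)\big)-Q(a')\Big).
\]
Here $\Delta_H^{-1}$ is taken modulo constants, with values of mean zero. For small $\varepsilon$, this map preserves a large fixed ball and has Lipschitz constant $O(\varepsilon^{1/4})$ there. Its fixed point makes $\Phi(u)$ constant. Since $M(u)=O(\varepsilon)$, we have $\chi_u>0$, and $u$ is smooth by elliptic regularity. Finally $\|u\|_\infty=O(1/k)$.
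\end{proof}

\begin{proof}[Proof of Theorem \ref{large}(2)]
Let $\cS\subset E$ be a saturated subsheaf of rank $q$ whose slope exceeds that of $E$. It is a subbundle on an open set $X^\circ$ whose complement is analytic of codimension at least two. Let $p:P'\to P$ be a resolution on which the image of $\pi^*\cS\otimes\cO_P(-1)\to\cO_P$ becomes $\cO(-Y')$. Over $X^\circ$ we take $p$ to be the blow-up of the projective bundle of $E/\cS$. Then $Y'$ has one horizontal component $Y$, and $A(Y)=q$.

Put $\zeta=p^*c_1(\cO_P(1))$ and $\zeta'=\zeta-[Y']$. The class $\zeta'$ is pulled back from the relatively ample tautological class on $\mathrm{Proj}(\mathrm{Sym}\,\cS)$. So for large $k$ the class $p^*\xi-\tau[Y']$ is nef for $0\le\tau\le1$. Hence
\[
\xi^NS(Y)\ge\int_0^1\big((1-\tau)\zeta+\tau\zeta'+k[\omega]\big)^Nd\tau .
\]

We compute the two leading coefficients in $k$. This can be done over $X^\circ$, since $H^2(X)\to H^2(X^\circ)$ is injective. There $P'$ is the projective bundle of an extension of $E/\cS$ by $\cO(1)$, over the projective bundle of $\cS$, and its tautological class is $\zeta$. Consequently:
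\begin{itemize}
\item $\zeta^{m-i}\zeta'^i$ pushes forward to $1$ if $i<q$, and to $0$ otherwise;
\item $\zeta^{m+1-i}\zeta'^i$ pushes forward to $c_1(E)$ if $i<q$, to $c_1(\cS)$ if $i=q$, and to $0$ otherwise.
\end{itemize}
Using $\int_0^1((1-\tau)\zeta+\tau\zeta')^jd\tau=\frac1{j+1}\sum_i\zeta^{j-i}\zeta'^i$, we find
\[
\xi^N\Big(S(Y)-\frac qr\Big)\ge\binom N{n-1}\frac{k^{n-1}}{r+1}\Big(c_1(\cS)-\frac qr\,c_1(E)\Big)\cdot[\omega]^{n-1}+O(k^{n-2}).
\]
The right side is positive for large $k$. Thus $rS(Y)>A(Y)$.
\end{proof}

\section{An Inequality for the Top Segre Class}\label{sec:segre}

\begin{proof}[Proof of Theorem \ref{segre}]
Let $u$ solve \eqref{eq}, and let $\langle\cdot\rangle$ be the fibre average for $\mu_{\lambda u}$. Put $f=\mu_{\lambda u}/(\chi_u^V)^m$. Then $\langle f^{-1}\rangle=1$, and the equation says that $(\chi_u^H)^n=f\eta$.

Since $\chi_{\lambda u}\ge\lambda\chi_u$, we have $\chi^H_{\lambda u}\ge\lambda\chi^H_u$. So Lemma \ref{bern}(2) gives $\Omega_{\lambda u}\ge\lambda\langle\chi_u^H\rangle$. The concavity of $\det^{1/n}$ and Jensen's inequality now give, at every point of $X$,
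\begin{equation}\label{chain}
\Big(\frac{\Omega_{\lambda u}^n}\eta\Big)^{1/n}\ge\lambda\Big(\frac{\langle\chi_u^H\rangle^n}{\eta}\Big)^{1/n}\ge\lambda\langle f^{1/n}\rangle\ge\lambda\langle f^{-1}\rangle^{-1/n}=\lambda .
\end{equation}
Integrating, we obtain $(s_1/r)^n\ge\lambda^n\int_X\eta=\lambda^ns_n/\binom Nn$. By Proposition \ref{exist}, this holds for all $0<\lambda<\min\{\delta,1\}$. As $s_1$ is a K\"ahler class by Lemma \ref{bern}(2), the asserted inequality follows in all cases.

Now let $u$ be a solution for $\lambda=1$, and suppose that $(s_1/r)^n=\int_X\eta$. Then equality holds throughout \eqref{chain}. Equality in Jensen's inequality gives $f=1$. So $\chi_u^V$ is K\"ahler-Einstein on each fibre. It is therefore a Fubini-Study metric, and $G$ is dual to a Hermitian metric $h$.

Equality in the concavity step shows that the forms $\chi_u^H$ at the points of one fibre are proportional. They have the same determinant, so they coincide. Thus $\langle F_hv,v\rangle_h$ does not depend on the unit vector $v$, and $h$ is projectively flat.
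\end{proof}

\section{An Example on $\mathbb P^3$}\label{sec:example}

Let $E=T\mathbb P^3$ with its Fubini-Study metric. Let $\omega\in c_1(\cO(1))$ be the Fubini-Study form, and take $\theta=(a-1)\omega$ with $a>0$. At the origin of an affine chart,
\[
\Theta=a\,\omega\,\Id+R,\qquad R_{ij}=\tfrac{\sqrt{-1}}{2\pi}dz^i\wedge d\bar z^j .
\]
Since $R^2=-\omega\wedge R$, we have $\Theta^j=a^j\omega^j\Id+(a^j-(a-1)^j)\,\omega^{j-1}\wedge R$. Hence
\[
\Theta^3=\tfrac13\big(4a^3-(a-1)^3\big)\,\omega^3\,\Id .
\]
So we have a path of global solutions of the vbMA equation \eqref{vbma}, for all $a>0$. They are elliptic for large $a$, because $\Theta/a\to\omega\,\Id$.

Evaluate the principal symbol at the covector $dz^3$ on $\Psi=\mathrm{diag}(1,1,0)$. Only the restriction of $\Theta$ to $\{z^3=0\}$ contributes, and it commutes with $\Psi$. Up to a non-zero constant the result is
\[
\sum_{j=0}^2\Theta^j\wedge\Psi\,dz^3\wedge d\bar z^3\wedge\Theta^{2-j}=\tfrac32\big(3a^2-(a-1)^2\big)\,\omega^2\wedge dz^3\wedge d\bar z^3\,\Psi .
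\]
This vanishes at $a=(\sqrt3-1)/2$. So the loss of ellipticity found at a point in \cite{CG} occurs along a path of solutions of the twisted equation on a compact manifold.

On the other hand, $\langle\Theta v,v\rangle$ has eigenvalues $a,a,a+1$ with respect to $\omega$ for every unit vector $v$. So the same metric solves the FMA equation with $\eta=a^2(a+1)\omega^3$, and satisfies condition $K$, for every $a>0$. Since $E$ is simple, Theorem \ref{main} shows that $(E,\theta)$ is stable for all $a>0$. Hence \eqref{fma} is uniquely solvable up to scale for every volume form of the right mass.

\end{document}
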